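\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ev}{ev}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\title{The Maximal Rank of Finite Hamiltonian Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite abelian group of Hamiltonian diffeomorphisms of a closed connected symplectic $2n$-manifold is generated by $2n$ elements. The bound is sharp for every $n$, and it is rigid: if a subgroup needs $2n$ generators, then it contains $(\Z/2)^{2n}$ and the manifold is homeomorphic to a product of $n$ two-spheres. No assumption is made on the topology or the Chern class of the manifold. The bound follows from a fixed point theorem: every elementary abelian $p$-group of Hamiltonian diffeomorphisms has an orbit with at most $p^n$ points.
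\end{abstract}

\section{Introduction}

A finite group of symmetries can have more independent commuting generators than any torus acting on the same space. The rotations of the round two-sphere contain only one-dimensional tori, but the half-turns about three perpendicular axes generate a copy of $(\Z/2)^2$. In this paper we ask how far this phenomenon can go in symplectic geometry. We find that products of this example are extremal, and that the extremal manifold is unique up to homeomorphism.

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n\geq 2$, and $\Ham(M)$ is its group of Hamiltonian diffeomorphisms. Recall that a torus in $\Ham(M)$ has dimension at most $n$. Indeed, a generic component of the moment map attains its maximum at a point fixed by the whole torus, and the tangent representation there embeds the torus in $U(n)$. A finite group has no moment map, and it need not have a fixed point. Each of its elements is Hamiltonian isotopic to the identity, but the isotopies need not commute with the group. Nonetheless, we have the following bound.

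\begin{theorem}\label{thm:rank}
Every finite abelian subgroup of $\Ham(M)$ is generated by $2n$ elements. Equivalently, if $p$ is prime and $(\Z/p)^r$ embeds in $\Ham(M)$, then $r\leq 2n$.
\end{theorem}

The fixed point of the torus is replaced by a small orbit.

\begin{theorem}\label{thm:orbit}
Every elementary abelian $p$-subgroup of $\Ham(M)$ has an orbit with at most $p^n$ points.
\end{theorem}

The group $(\Z/2)^{2n}\subset SO(3)^n$ acts on $(S^2)^n$ by Hamiltonian diffeomorphisms, and each of its orbits has at least $2^n$ points. Thus Theorem \ref{thm:rank} is sharp for every $n$, as is Theorem \ref{thm:orbit} for $p=2$. Our third result treats the case of equality.

\begin{theorem}\label{thm:rigidity}
If $(\Z/p)^{2n}$ embeds in $\Ham(M)$, then $p=2$ and $M$ is homeomorphic to $(S^2)^n$.
\end{theorem}

In particular, the topology of $(S^2)^n$ is determined, among closed symplectic $2n$-manifolds, by one abstract finite subgroup of its Hamiltonian group. The bound also constrains nonabelian and infinite groups. Write $\SAut(F_m)$ for the group of automorphisms of the free group $F_m$ which have determinant one on its abelianization.

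\begin{corollary}\label{cor}
\begin{enumerate}[(a)]
\item If a direct product of $m$ nonabelian finite simple groups embeds in $\Ham(M)$, then $m\leq n$. If $m=n$, then $M$ is homeomorphic to $(S^2)^n$.
\item If $m\geq 2n+3$, then every homomorphism $\SAut(F_m)\to\Ham(M)$ is trivial.
\end{enumerate}
\end{corollary}

\begin{remark}
We determine the largest rank over all primes, but not the largest rank for each odd prime separately. For odd $p$ the theorems give $r\leq 2n-1$, while the best examples we know, such as toric manifolds, have $r=n$.
\end{remark}

\paragraph{Torsion in Hamiltonian groups.}
Polterovich \cite{Pol} showed that $\Ham(M)$ is torsion-free when $\pi_2(M)=0$. Atallah and Shelukhin \cite{AS} extended this to much larger classes of manifolds by means of Smith theory in Floer homology; see \cite{BSWX} for equivariant Floer-theoretic methods on general closed symplectic manifolds. These works concern one diffeomorphism at a time. The closest earlier result on noncyclic groups is due to Mundet i Riera \cite{Mun}: every finite subgroup of $\Ham(M)$ has an abelian subgroup which is generated by $n$ elements and whose index is bounded in terms of the cohomology of $M$. This gives $r\leq n$ once $p$ is large relative to $M$. For a fixed prime, the resulting bound depends on the cohomology of $M$, as does the classical bound of Mann and Su \cite{MannSu}.

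\paragraph{Homologically trivial actions.}
Hamiltonian diffeomorphisms act trivially on homology. Browder \cite{Br1,Br2} and Carlsson \cite{Car} discovered that for such actions each homological degree can account for at most one factor of $p$ in the size of the smallest orbit. Their methods give an orbit with at most $p^{2n}$ points, and hence $r\leq 3n$. This bound on orbits cannot be improved for symplectomorphisms isotopic to the identity, since $(\Z/p)^{2n}$ acts freely on $T^{2n}$ by translations. The same example shows that Theorem \ref{thm:rigidity} needs the Hamiltonian hypothesis. We use the counting principle of Browder and Carlsson, and show that a Hamiltonian action spends \emph{two} degrees on each factor of $p$. The symplectic input is the integral splitting theorem of Abouzaid, McLean and Smith \cite{AMS}.

\paragraph{Cremona groups.}
Theorem \ref{thm:rank} answers the symplectic counterpart of a well-studied question in birational geometry. After work of Beauville \cite{Bea} on surfaces, Koll\'ar and Zhuang \cite{KZ} proved that a finite abelian group acting faithfully on a rationally connected complex variety of dimension $n$ is generated by $2n$ elements. Their proof relies on the equality $\chi(\mathcal{O})=1$, whereas here the Todd genus may vanish. The algebraic bound is not rigid, as $(\Z/2)^4$ acts both on $\mathbb{P}^1\times\mathbb{P}^1$ and on quartic del Pezzo surfaces.

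\paragraph{Outline of the argument.}
Section \ref{sec:example} explains the method on the two-sphere. Section \ref{sec:review} recalls the facts about Borel cohomology that we use and states the two results from virtual pseudoholomorphic curve theory on which the paper depends. In Section \ref{sec:filtration} we build a filtration of equivariant cohomology with $n+1$ levels, and show that every transfer map lowers it. This yields Theorems \ref{thm:rank} and \ref{thm:orbit}. Section \ref{sec:rigidity} proves Theorem \ref{thm:rigidity}. We show that the fixed submanifolds of an extremal action are arranged like the faces of a cube, use them to construct a map to $(S^2)^n$, compute the fundamental group with holomorphic spheres, and finish with surgery theory. The cube is a finite analog of the one which appears for semifree circle actions with isolated fixed points \cite{TW}.

\section{Orbit Classes: An Elementary Example}\label{sec:example}

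This section is informal and is not needed for the proofs.

Let $E=\langle g,h\rangle\subset SO(3)$ be generated by the half-turns about the vertical axis and about a horizontal axis. Then
\[ H^*_E(S^2;\F_2)=\F_2[a,b]/(a^2b+ab^2), \]
where $a,b$ is the basis of $H^1(BE;\F_2)$ dual to $g,h$. The north pole $x$ is fixed by $g$, and so has a Poincar\'e dual $t_x\in H^2_{\langle g\rangle}(S^2;\F_2)$. Forgetting the action sends $t_x$ to the top class of the sphere.

Now transfer $t_x$ from $\langle g\rangle$ to $E$. The result is the class of the orbit formed by the two poles. Its nonequivariant image is twice the top class, which is zero. The orbit class itself is nonzero, since it restricts to a nonzero Euler class at $x$; in fact it equals $a(a+b)$. So one transfer has carried a class of degree two on the fiber to a class pulled back from $BE$. Any further transfer would kill it.

In general, an orbit with $p^k$ points is obtained from a point by $k$ transfers. We will show that each transfer costs two degrees on the fiber, even if $M$ has odd cohomology, and that the class of a smallest orbit is never zero. Hence $2k\leq 2n$.

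\section{Review of Borel Cohomology and Hamiltonian Topology}\label{sec:review}

Fix a prime $p$. Cohomology has coefficients in $\F_p$ unless we say otherwise, and $b(X)=\dim H^*(X)$.

\paragraph{Transfers.}
Let $E$ be an elementary abelian $p$-group and $D$ a bounded below complex of $\F_p[E]$-modules. For a subgroup $K\subset E$, set $H^*(K;D)=\Ext^*_{\F_p[K]}(\F_p,D)$. Since $E$ is abelian, it acts on $H^*(K;D)$ through its action on $D$. For $K\subset K'$ there is a transfer map
\[ \tr_K^{K'}:H^*(K;D)\to H^*(K';D). \]
The action and the transfer are natural in $D$ as an object of the derived category, and transfers are transitive. When $D$ is the singular cochain complex of an $E$-space $X$, we recover the Borel cohomology $H^*_K(X)$, and $\tr_K^{K'}$ is the transfer of the finite covering between the two Borel constructions.

\begin{lemma}\label{lem:trivial}
Suppose that $D$ is finite-dimensional, with zero differential and trivial action. If $K\subsetneq K'$, then $\tr_K^{K'}=0$.
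\end{lemma}
\begin{proof}
The group $K$ is a direct factor of $K'$, so restriction $H^*(K';D)\to H^*(K;D)$ is onto. Restriction followed by transfer is multiplication by $[K':K]$, which is zero in $\F_p$.
\end{proof}

\paragraph{Point classes.}
If $K$ acts smoothly on a closed oriented $d$-manifold $N$, preserving the orientation and fixing a point $y$, we write $t_y\in H^d_K(N)$ for the equivariant Poincar\'e dual of $y$. It restricts at $y$ to the Euler class of the representation $T_yN$, and to zero at every other fixed point.

\paragraph{Smith theory.}
If an elementary abelian $p$-group $K$ acts smoothly on a closed manifold $N$, then
\begin{equation}\label{eq:smith}
b(N^K)\leq b(N).
\end{equation}
If equality holds, then $H^*_K(N)\to H^*(N)$ is onto, and by the Leray--Hirsch theorem its kernel is $H^{>0}(BK)\cdot H^*_K(N)$; see \cite{AP}. We also recall that the Lefschetz number of a diffeomorphism $g$ of finite order is $\chi(N^g)$.

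\paragraph{Two symplectic results.}
The following theorems hold for all closed symplectic manifolds. Neither involves a group action, so we will never need equivariant transversality.

\begin{theorem}[Abouzaid--McLean--Smith \cite{AMS}]\label{thm:AMS}
Let $P\to S^2$ be the bundle with fiber $M$ clutched by a smooth loop of Hamiltonian diffeomorphisms. Then $H^*(P;\Z)\cong H^*(M\times S^2;\Z)$ as graded abelian groups.
\end{theorem}

By universal coefficients $b(P)=2b(M)$, so the mod $p$ Serre spectral sequence of $P\to S^2$ has $d_2=0$. The rational version of Theorem \ref{thm:AMS}, due to Lalonde, McDuff and Polterovich \cite{LMP,McD}, would not suffice here.

\begin{theorem}[Abouzaid--Blumberg \cite{AB}; see also Bai--Xu \cite{BX}]\label{thm:arnold}
If $\phi\in\Ham(M)$ and $1$ is not an eigenvalue of $d\phi$ at any fixed point, then $\phi$ has at least $\dim H^*(M;\F_\ell)$ fixed points, for every prime $\ell$.
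\end{theorem}

Theorem \ref{thm:arnold} is used only in Section \ref{sec:rigidity}.

\section{Transfers and Small Orbits}\label{sec:filtration}

Let $E\subset\Ham(M)$ be an elementary abelian $p$-group. Fix an $E$-invariant almost complex structure $J$ compatible with $\omega$. The fixed set of any subgroup is then a union of closed $J$-complex submanifolds, and the stabilizer of a point acts unitarily on the tangent space there. This tangent representation is faithful because $M$ is connected.

Let $C$ be the singular cochain complex of $M$. For $j\in\Z$, let $C_j=\tau_{\leq 2j}C$ be the subcomplex consisting of all cochains of degree less than $2j$ and the cocycles of degree $2j$. The quotient $C_j/C_{j-1}$ has cohomology $H^{2j-1}(M)$ in degree $2j-1$, cohomology $H^{2j}(M)$ in degree $2j$, and no other cohomology.

\begin{proposition}\label{prop:split}
In the derived category of $\F_p[E]$-modules, $C_j/C_{j-1}$ is isomorphic to a finite-dimensional complex with zero differential and trivial action.
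\end{proposition}
\begin{proof}
Since $\Ham(M)$ is path connected, $E$ acts trivially on $H^*(M)$. A complex whose cohomology lies in two adjacent degrees is isomorphic to its cohomology exactly when its extension class vanishes. In our case this class lies in
\[ \Ext^2_{\F_p[E]}\big(H^{2j}(M),H^{2j-1}(M)\big)=\Hom\big(H^{2j}(M),H^2(BE)\otimes H^{2j-1}(M)\big). \]
Up to sign, it is the differential $d_2$ from bidegree $(0,2j)$ in the Serre spectral sequence of the Borel fibration $M_{hE}\to BE$. We show that this differential is zero.

Choose a CW model of $BE$ with one vertex, whose $2$-cells are attached along edge loops, and write $B^1\subset B^2$ for its first two skeleta. The map $H^2(BE)\to H^2(B^2)$ is injective, so we may restrict the fibration to $B^2$. The monodromy around each edge is an element of $E$; choose a Hamiltonian isotopy from the identity to this element. These isotopies trivialize the fibration over $B^1$. The fibration over $B^2$ is therefore pulled back from a bundle over $B^2/B^1$, which is a wedge of $2$-spheres. On each sphere, the clutching loop is a concatenation of translates of the chosen isotopies and their inverses, so it is a Hamiltonian loop. By Theorem \ref{thm:AMS}, $d_2$ vanishes over each sphere. By naturality it vanishes over the wedge, and hence over $B^2$.
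\end{proof}

\begin{definition}
For a subgroup $K\subset E$, set
\[ F_jH^*_K(M)=\im\big(H^*(K;C_j)\to H^*_K(M)\big). \]
\end{definition}

Thus $F_j=0$ for $j<0$, the level $F_0$ consists of the classes pulled back from $BK$, and $F_n$ is all of $H^*_K(M)$.

\begin{lemma}\label{lem:drop}
Let $K\subset E$ and $a\in F_jH^*_K(M)$.
\begin{enumerate}[(a)]
\item If $K\subsetneq K'\subset E$, then $\tr_K^{K'}a\in F_{j-1}H^*_{K'}(M)$.
\item If $s\in E$, then $(s-1)a\in F_{j-1}H^*_K(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lift $a$ to $\tilde a\in H^*(K;C_j)$. By Proposition \ref{prop:split} and Lemma \ref{lem:trivial}, both $\tr_K^{K'}$ and $s-1$ vanish on $H^*(K;C_j/C_{j-1})$. By naturality, $\tr_K^{K'}\tilde a$ and $(s-1)\tilde a$ map to zero in cohomology with coefficients in $C_j/C_{j-1}$. The long exact sequence shows that they come from $C_{j-1}$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
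Let $x\in M$ be a point whose stabilizer $H\subset E$ has the largest possible order. Then $\tr_H^E\,t_x\neq 0$ in $H^{2n}_E(M)$.
\end{lemma}
\begin{proof}
Write $E=H\times L$. By the choice of $H$, the group $L$ acts freely on $M^H$. Hence
\[ H^*_H(M^H)=H^*(BH)\otimes H^*(M^H),\qquad H^*_E(M^H)=H^*(BH)\otimes H^*(M^H/L), \]
and the transfer between these groups is the identity tensored with the transfer of the covering $M^H\to M^H/L$.

Let $\nu_x$ be the normal space to $M^H$ at $x$, and let $[x]\in H^*(M^H)$ be the ordinary Poincar\'e dual of $x$. By the self-intersection formula, $t_x$ restricts on $M^H$ to $e(\nu_x)\otimes[x]$. The representation $\nu_x$ is a sum of nontrivial complex characters of $H$. Their first Chern classes are nonzero elements of a polynomial subalgebra of $H^*(BH)$, so $e(\nu_x)\neq0$. The covering transfer takes $[x]$ to the class of a point in the closed oriented manifold $M^H/L$, which is also nonzero. Since transfer commutes with restriction to $M^H$, the class $\tr_H^E\,t_x$ has nonzero restriction to $M^H$.
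\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Take $x$ and $H$ as in Lemma \ref{lem:nonzero}, and write $[E:H]=p^k$. The map $\tr_H^E$ is a composite of $k$ transfers of index $p$. Since $t_x\in F_n$, Lemma \ref{lem:drop}(a) places $\tr_H^E\,t_x$ in $F_{n-k}$. This class is nonzero, so $k\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
In the same notation, $H$ acts faithfully and unitarily on $T_xM\cong\C^n$. Diagonalizing this action gives $\rk H\leq n$, so
\begin{equation}\label{eq:count}
\rk E=\rk H+k\leq n+n.
\end{equation}
Finally, the minimal number of generators of a finite abelian group is the largest rank of its elementary abelian subgroups.
\end{proof}

\section{Actions of Maximal Rank}\label{sec:rigidity}

Assume from now on that $\rk E=2n$. Both terms in \eqref{eq:count} must equal $n$. In suitable unitary coordinates on $T_xM$, the group $H$ is therefore the full diagonal group $\mu_p^n$. The orbit $\Omega=Ex$ has $p^n$ points. As $E$ is abelian, $H$ fixes each of them, with the same tangent representation. We keep the splitting $E=H\times L$; the group $L$ acts simply transitively on $\Omega$. Let $g\in H$ be the element which acts on $T_xM$ as the scalar $e^{2\pi i/p}$.

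\subsection{The fixed points}

\begin{proposition}\label{prop:fixed}
We have $p=2$ and $M^g=M^H=\Omega$. Moreover, $\dim H^*(M;\F_\ell)\leq 2^n$ for every prime $\ell$.
\end{proposition}
\begin{proof}
Let $s_1,\dots,s_n$ be a basis of $L$. In $\F_p[L]$, the sum of all group elements is $\prod_i(s_i-1)^{p-1}$. By Lemma \ref{lem:drop}(b),
\[ t:=\sum_{y\in\Omega}t_y=\prod_{i=1}^n(s_i-1)^{p-1}\,t_x\ \in\ F_{n-n(p-1)}H^{2n}_{\langle g\rangle}(M). \]
The restriction of $t$ to $x$ is the Euler class of $T_xM$, which is nonzero. Hence $n-n(p-1)\geq 0$, so $p=2$ and $t\in F_0$. Thus $t$ is pulled back from $B\langle g\rangle$, and it has the same nonzero restriction to every point of $M^g$. But $t$ restricts to zero at any fixed point outside $\Omega$. We conclude that $M^g=\Omega$, and then $M^H=\Omega$ as well.

The Hamiltonian diffeomorphism $g$ thus has exactly $2^n$ fixed points, and its differential is $-1$ at each of them. The last assertion follows from Theorem \ref{thm:arnold}.
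\end{proof}

\subsection{The cube of faces}

Let $g_i\in H$ be the element which changes the sign of the $i$-th complex coordinate of $T_xM$ and fixes the others. For $I\subset[n]=\{1,\dots,n\}$, put $g_I=\prod_{i\in I}g_i$.

\begin{definition}
An \emph{$I$-face} is a connected component of $M^{g_I}$. A \emph{$j$-edge} is an $I$-face for $I=[n]\setminus\{j\}$.
\end{definition}

\begin{lemma}\label{lem:faces}
Every $I$-face $N$ is $H$-invariant, has real codimension $2|I|$, and satisfies $b(N)=|N\cap\Omega|$. We have $M^{g_I}=\bigcap_{i\in I}M^{g_i}$, and this intersection is transverse. Every edge is a $2$-sphere containing exactly two points of $\Omega$.
\end{lemma}
\begin{proof}
A face which meets $\Omega$ is $H$-invariant. So \eqref{eq:smith} gives $|N\cap\Omega|\leq b(N)$ for every face. Summing over the $I$-faces and using \eqref{eq:smith} again, together with Proposition \ref{prop:fixed}, we get
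\[ 2^n=|\Omega|\leq b(M^{g_I})\leq b(M)\leq 2^n. \]
Thus $|N\cap\Omega|=b(N)$ for each $N$, and in particular $N$ contains a point $y\in\Omega$. The space $T_yN$ is spanned by the coordinate lines with index outside $I$. This gives the codimension. It also shows that each $g_i$ with $i\in I$ acts trivially on $T_yN$, and hence on $N$. Therefore $M^{g_I}=\bigcap_{i\in I}M^{g_i}$. The tangent space of a common fixed set is the intersection of the tangent spaces, and here the codimensions add, so the intersection is transverse.

All elements of $E$ have Lefschetz number $\chi(M)$. Hence $\chi(M^{g_I})=\chi(M^g)=2^n=b(M^{g_I})$, and faces have no odd cohomology. So an edge is a sphere, and it contains $b(S^2)=2$ points of $\Omega$.
\end{proof}

Let $l_j\in L$ be the nontrivial element for which the $j$-edge through $x$ contains $l_jx$. Since $L$ permutes the $j$-edges, the $j$-edge through any $y\in\Omega$ contains $l_jy$. The next lemma is an instance of the Chang--Skjelbred principle \cite{CS}; we give a direct proof.

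\begin{lemma}\label{lem:connected}
For every $I$-face $N$, the set $N\cap\Omega$ is a single orbit of the group $\langle l_j:j\notin I\rangle$.
\end{lemma}
\begin{proof}
For $j\notin I$, a $j$-edge which meets $N$ is contained in $N$. Thus $N\cap\Omega$ is a union of orbits; let $\Gamma$ be one of them. Write $H^*(BH)=\F_2[w_1,\dots,w_n]$, with the $w_i$ dual to the $g_i$. The $j$-th coordinate line then has Euler class $w_j^2$. Define an $H^*(BH)$-linear map
\[ \Phi:H^*_H(N)\to H^*(BH),\qquad \Phi(a)=\sum_{y\in\Gamma}a|_y. \]
On a $j$-edge, $g_j$ is conjugate to a half-turn and the other $g_i$ act trivially. So the edge is equivariantly the one-point compactification of the $j$-th coordinate line. By the Thom isomorphism, $a|_y+a|_{l_jy}$ is divisible by $w_j^2$ for $j\notin I$. Grouping the points of $\Gamma$ into pairs, we see that $\Phi(a)$ is divisible by each such $w_j^2$, and hence by
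\[ e=\prod_{j\notin I}w_j^2. \]
Since $\deg e=\dim N$, the map $\Phi$ vanishes in degrees less than $\dim N$.

Suppose that there are points $y\in\Gamma$ and $y'\in(N\cap\Omega)\setminus\Gamma$, and form their point classes in $H^*_H(N)$. As $N$ is connected, $t_y+t_{y'}$ maps to zero in $H^*(N)$. Equality holds in \eqref{eq:smith} for the action of $H$ on $N$, so $t_y+t_{y'}=\sum_iw_ia_i$ with $\deg a_i=\dim N-1$. It follows that $\Phi(t_y+t_{y'})=0$. On the other hand $\Phi(t_y+t_{y'})=e\neq0$, which is a contradiction.
\end{proof}

Taking $I=\emptyset$, we see that $l_1,\dots,l_n$ generate $L$, and so form a basis. They identify $\Omega$ with the cube $\F_2^n$, with origin $x$. The $I$-faces correspond bijectively to the subcubes on which the coordinates in $I$ are constant. In particular, $M^{g_i}$ has exactly two components, namely the component $D_i$ through $x$ and $D_i'=l_iD_i$. The intersection
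\[ D_I=\bigcap_{i\in I}D_i \]
is the $I$-face through $x$. It satisfies $b(D_I)=2^{n-|I|}$, and we have $D_\emptyset=M$ and $D_{[n]}=\{x\}$.

\subsection{A map to the product of spheres}

Since $l_i$ is isotopic to the identity and preserves $J$, the disjoint submanifolds $D_i$ and $D_i'$ represent the same integral homology class. The Euler class of the normal bundle of $D_i$ is the restriction to $D_i$ of the Poincar\'e dual of this class, so it vanishes. The normal bundle is thus trivial. The Pontryagin--Thom collapse gives a smooth map $f_i:M\to S^2=\C\cup\{\infty\}$ with regular value $0$ and $f_i^{-1}(0)=D_i$. Set
\[ f=(f_1,\dots,f_n):M\to Q=(S^2)^n,\qquad Q_I=\{z\in Q: z_i=0\text{ for }i\in I\}. \]
By Lemma \ref{lem:faces}, the map $f$ is transverse to each $Q_I$, and $f^{-1}(Q_I)=D_I$. Write $f_I:D_I\to Q_I$ for the restriction.

\begin{proposition}\label{prop:homology}
Each $f_I$ has degree one and induces isomorphisms on homology with coefficients in $\F_2$ and in $\Q$. The map $f$ induces an isomorphism on integral homology.
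\end{proposition}
\begin{proof}
The origin is a regular value of $f_I$ whose only preimage is $x$, so $f_I$ has degree one for the complex orientations. Hence $f_I$ is surjective on homology with any field coefficients. Now
\[ \dim H_*(D_I;\Q)\leq\dim H_*(D_I;\F_2)=2^{n-|I|}=\dim H_*(Q_I), \]
which proves the first assertion. In the same way, Proposition \ref{prop:fixed} shows that $f$ is an isomorphism on homology with coefficients in $\F_\ell$ for every prime $\ell$. The second assertion follows.
\end{proof}

\subsection{Holomorphic spheres and the fundamental group}

We use the classical theory of pseudoholomorphic spheres \cite{Gro,MS}. We also use positivity of intersections \cite[Proposition 7.1]{CM}: a $J$-holomorphic sphere which is not contained in a $J$-complex hypersurface meets it at finitely many points, each of positive multiplicity, and the multiplicity is one exactly at the transverse intersections.

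\begin{proposition}\label{prop:pi1}
For $j\notin I$, the map $\pi_1(D_{I\cup\{j\}},x)\to\pi_1(D_I,x)$ is onto. Consequently, $M$ is simply connected.
\end{proposition}
\begin{proof}
\emph{Step 1: Spheres for the invariant almost complex structure.}
For a nonconstant $J$-holomorphic sphere $v$ in $M$, put $d_i(v)=v\cdot D_i=v\cdot D_i'$. The sphere cannot lie in both $D_i$ and $D_i'$, so $d_i(v)\geq0$. By Proposition \ref{prop:homology} these numbers determine the homology class of $v$, and so they are not all zero. Let $S$ be the $j$-edge through $x$, and let $A\in H_2(M;\Z)$ be its class. Then $d_i(S)=\delta_{ij}$. It follows that $A$ is not a sum of two or more classes of nonconstant $J$-holomorphic spheres.

Put $N=D_I$, and call a sphere in $N$ an \emph{$A$-sphere} if its class in $M$ is $A$. A $J$-holomorphic $A$-sphere meets $D_j'$, so it is not contained in $D_j$. It therefore meets the hypersurface $D_{I\cup\{j\}}\subset N$ exactly once, and transversely. If it passes through $x$, then for each $i\neq j$ it meets $D_i$ while having $d_i=0$, so it lies in $D_i$. Hence $S$ is the only $J$-holomorphic $A$-sphere through $x$.

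The bundle $TN|_S$ splits under $H$ into $TS$ and the normal bundles of the $D_i$ with $i\notin I\cup\{j\}$. These normal bundles are trivial. The elements $g_i$ with $i\neq j$ fix $S$ pointwise, act on the summands by distinct characters, and commute with the linearized Cauchy--Riemann operator. This operator is therefore a direct sum of real Cauchy--Riemann operators on line bundles of degrees $2,0,\dots,0$ over $S^2$. Each of them is surjective. In degree zero the kernel has real dimension two and its nonzero elements have no zeros, so it maps isomorphically to each fiber \cite[Appendix C]{MS}. Thus $S$ is regular, and the evaluation map on the space of one-pointed $A$-spheres is a local diffeomorphism at $(S,x)$.

By Proposition \ref{prop:homology}, $H_2(N;\Q)$ injects into $H_2(M;\Q)$. So all $A$-spheres have the same Chern number in $N$ as $S$, namely $2$.

\emph{Step 2: Perturbation.}
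Choose a compatible almost complex structure $J'$ on $N$ which is close to $J|_N$ and regular for simple spheres. It need not be invariant. Since $A$ is indecomposable for $J$, Gromov compactness gives the following when $J'$ is close enough: there are no nodal or multiply covered $J'$-holomorphic $A$-spheres, and every $J'$-holomorphic $A$-sphere is $C^1$-close to a $J$-holomorphic one after reparameterization. The moduli space of one-pointed $J'$-holomorphic $A$-spheres is then a closed manifold of dimension $\dim N$. By Step 1 and the implicit function theorem:
\begin{itemize}
\item every such sphere meets $D_{I\cup\{j\}}$ exactly once, and transversely;
\item $x$ is a regular value of the evaluation map $\ev$, and has exactly one preimage.
\end{itemize}

\emph{Step 3: The fundamental group.}
Let $U$ be the component of the moduli space containing the preimage of $x$. Lift $\ev:U\to N$ to the connected cover of $N$ associated with the subgroup $\ev_*\pi_1(U)$. The points of this cover lying over $x$ are regular values of the lift. As $U$ is closed, their numbers of preimages all have the same parity. These numbers sum to one, so the cover is trivial. Thus $\pi_1(U)\to\pi_1(N)$ is onto.

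Forgetting the marked point exhibits $U$ as an $S^2$-bundle. Placing the marked point on $D_{I\cup\{j\}}$ defines a section of this bundle. The section induces an isomorphism on fundamental groups, and $\ev$ maps its image into $D_{I\cup\{j\}}$. This proves the first assertion. Applying it along the chain $\{x\}=D_{[n]}\subset D_{[n-1]}\subset\dots\subset D_\emptyset=M$ proves the second.
\end{proof}

\subsection{The homeomorphism type}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
We saw in Proposition \ref{prop:fixed} that $p=2$. By Propositions \ref{prop:homology} and \ref{prop:pi1} and Whitehead's theorem, $f:M\to Q$ is a homotopy equivalence. This settles $n=1$, and for $n=2$ the theorem follows from Freedman's classification \cite{Fre}, as $M$ is smooth.

For $n\geq3$ we use Sullivan's method of splitting invariants. The topological surgery exact sequence and the vanishing of $L_{2n+1}(\Z)$ show that $f$ is homotopic to a homeomorphism if its normal invariant $\eta:Q\to G/\mathrm{Top}$ is null-homotopic. Recall also that for $q\geq1$ the surgery obstruction gives an isomorphism $\pi_{2q}(G/\mathrm{Top})\cong L_{2q}(\Z)$, and that this group is detected by the signature if $q$ is even and by the Kervaire invariant if $q$ is odd \cite{KS,Wall}.

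Give $Q$ the product cell structure. Its cells have even dimension, and their closures are the $Q_I$. Suppose inductively that $\eta$ has been deformed to be constant on the $(2q-2)$-skeleton. Its restriction to the $2q$-skeleton then factors through a wedge of spheres. This defines an element $\eta_I\in\pi_{2q}(G/\mathrm{Top})$ for each $I$ with $|I|=n-q$, and $\eta_I$ is the surgery obstruction of $\eta|_{Q_I}$.

By transversality, $\eta|_{Q_I}$ is represented by a degree one normal map whose underlying map is $f_I$. By Proposition \ref{prop:homology}, the homology kernels of $f_I$ over $\Q$ and over $\F_2$ are zero. Its signature and Kervaire obstructions therefore vanish. Thus every $\eta_I$ is zero, and $\eta$ is null-homotopic on the $2q$-skeleton. At $q=n$ we find that $\eta$ is null-homotopic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) By the theorems of Feit--Thompson, Burnside and Brauer--Suzuki, a Sylow $2$-subgroup of a nonabelian finite simple group is not trivial, cyclic or generalized quaternion. It therefore contains $(\Z/2)^2$. A product of $m$ such groups contains $(\Z/2)^{2m}$, and Theorems \ref{thm:rank} and \ref{thm:rigidity} apply.

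(b) Let $V\cong(\Z/2)^{m-1}$ be the group of automorphisms which invert an even number of the generators of $F_m$ and fix the others. By Bridson and Vogtmann \cite[Proposition 3.1]{BV}, for $m\geq3$ a homomorphism out of $\SAut(F_m)$ either has a kernel of order at most two on $V$ or factors through $SL_m(\F_2)$. In the first case its image contains $(\Z/2)^{m-2}$, which contradicts Theorem \ref{thm:rank}. The group $SL_m(\F_2)$ is simple and contains $(\Z/2)^{m-1}$, so in the second case Theorem \ref{thm:rank} forces the image to be trivial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. Abouzaid and A. J. Blumberg, \emph{Arnold conjecture and Morava K-theory}, arXiv:2103.01507.

\bibitem{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem{AP} C. Allday and V. Puppe, \emph{Cohomological Methods in Transformation Groups}, Cambridge University Press, 1993.

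\bibitem{AS} M. S. Atallah and E. Shelukhin, \emph{Hamiltonian no-torsion}, Geom. Topol. 27 (2023).

\bibitem{BSWX} S. Bai, E. Shelukhin, N. Wilkins and G. Xu, \emph{Quantum Steenrod powers and Hamiltonian maps}, arXiv:2607.25960.

\bibitem{BX} S. Bai and G. Xu, \emph{Arnold conjecture over integers}, arXiv:2209.08599.

\bibitem{Bea} A. Beauville, \emph{$p$-elementary subgroups of the Cremona group}, J. Algebra 314 (2007).

\bibitem{BV} M. R. Bridson and K. Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. 86 (2011).

\bibitem{Br1} W. Browder, \emph{Cohomology and group actions}, Invent. Math. 71 (1983).

\bibitem{Br2} W. Browder, \emph{Actions of elementary abelian $p$-groups}, Topology 27 (1988).

\bibitem{Car} G. Carlsson, \emph{On the homology of finite free $(\Z/2)^n$-complexes}, Invent. Math. 74 (1983).

\bibitem{CS} T. Chang and T. Skjelbred, \emph{The topological Schur lemma and related results}, Ann. of Math. 100 (1974).

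\bibitem{CM} K. Cieliebak and K. Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. 5 (2007).

\bibitem{Fre} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Princeton University Press, 1977.

\bibitem{KZ} J. Koll\'ar and Z. Zhuang, \emph{Essential dimension of isogenies}, preprint, 2024.

\bibitem{LMP} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).

\bibitem{MannSu} L. N. Mann and J. C. Su, \emph{Actions of elementary $p$-groups on manifolds}, Trans. Amer. Math. Soc. 106 (1963).

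\bibitem{McD} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., American Mathematical Society, 2012.

\bibitem{Mun} I. Mundet i Riera, \emph{Finite subgroups of Ham and Symp}, Math. Ann. 370 (2018).

\bibitem{Pol} L. Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. 150 (2002).

\bibitem{TW} S. Tolman and J. Weitsman, \emph{On semifree symplectic circle actions with isolated fixed points}, Topology 39 (2000).

\bibitem{Wall} C. T. C. Wall, \emph{Surgery on Compact Manifolds}, 2nd ed., American Mathematical Society, 1999.

\end{thebibliography}
\end{document}
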